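\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{pro}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{conjx}[thmx]{Conjecture}
\newcommand{\WS}{(W,S)}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ca}[1]{\mathcal{#1}}

\title{On the growth of Coxeter groups and of their subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Terragni, a Coxeter system of exponential growth has growth rate at least $\tau=1.138\dots$, and $\tau$ is a Perron number.
It is shown that a gap above $1$ persists for all generating sets and all subgroups: a finitely generated subgroup of a Coxeter group is virtually abelian, or has growth rate larger than $1.002$ with respect to every finite generating set (cf.~Thm.~\ref{thm:gap}).
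For generating sets of reflections the optimal bound $\tau$ is obtained (cf.~Thm.~\ref{thm:refl}).

It is also proven that the growth rate of every Coxeter system of exponential growth is a Perron number (cf.~Thm.~\ref{thm:perron}). For cocompact hyperbolic reflection groups this was conjectured by Kellerhals and Perren.

\medskip
\noindent\textbf{2020 MSC:} 20F55 (Primary), 20F65, 20F67, 11R06 (Secondary).

\smallskip
\noindent\textbf{Keywords:} Coxeter groups, uniform exponential growth, Perron numbers.
\end{abstract}

\maketitle

\section*{Introduction}

The growth rate $\omega(G,X)$ of a finitely generated group $G$ depends on the generating set $X$, and lower bounds valid for all $X$ are hard to obtain.
For subgroups of $\mathrm{GL}_d$ which are not virtually solvable there is such a bound $c(d)>1$ (cf.~\cite{Bre}). It necessarily degenerates as $d\to\infty$ (cf.~\cite{GH}), even for the groups $\mathrm{GL}_d(\mathbb Z)$ themselves (cf.~\cite{SS}).

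For Coxeter groups with their Coxeter generators there is no such degeneration.
Terragni proved that $\omega\WS\geq\tau=1.138\dots$ whenever $W$ is not virtually abelian, where $\tau$ is the growth rate of $E_{10}$, and that $\tau$ is a Perron number (cf.~\cite[Thm.~B]{Ter}).
Other generating sets may grow more slowly than the Coxeter generators, as Bossart and Bucher showed for $C_2\ast\mathrm{Sym}(5)$ (cf.~\cite{BoB}).
A bound for all generating sets which is independent of the rank is known for groups splitting as suitable amalgams (cf.~\cite{BT}), but this does not apply if all $m_{s,t}$ are finite.
The main result of this paper needs no such hypothesis.

\begin{thmx}\label{thm:gap}
Let $G$ be a finitely generated subgroup of a Coxeter group. If $G$ is not virtually abelian, then $\omega(G,X)>1.002$ for every finite generating set $X$ of $G$.
\end{thmx}

The best constant in Theorem~\ref{thm:gap} lies between $1.002$ and $\tau$; it is not determined here (cf.~\S\ref{s:conj}). For reflections the sharp statement holds, and it holds ball by ball.

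\begin{thmx}\label{thm:refl}
Let $\WS$ be a Coxeter system, and let $R$ be a finite set of reflections of $W$.
\begin{enumerate}
\item[(i)] If $R$ generates $W$, then for every $n$ the ball of radius $n$ with respect to $R$ is at least as large as the one with respect to $S$.
\item[(ii)] If $\langle R\rangle$ is not virtually abelian, then $\omega(\langle R\rangle,R)\geq\tau$.
\end{enumerate}
\end{thmx}

The arithmetic part of Terragni's theorem extends from $\tau$ to all growth rates.
Kellerhals and Perren conjectured, among other things, that growth rates of cocompact hyperbolic Coxeter groups are Perron numbers (cf.~\cite{KP}).
The Perron property has been verified for several classes, e.g., for reflection groups of finite covolume in $\mathbb H^3$ (cf.~\cite{Yuk}), for right-angled and for $\infty$-spanned systems (cf.~\cite{KT1,KT2}), and for certain systems with two-dimensional Davis complex (cf.~\cite{BY}).

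\begin{thmx}\label{thm:perron}
Let $\WS$ be a Coxeter system such that $W$ is not virtually abelian. Then $\omega=\omega\WS$ is a Perron number.
If $\WS$ is irreducible, then the spheres have cardinality $c\,\omega^n+O(\theta^n)$ for some $c>0$ and $\theta<\omega$.
\end{thmx}

Theorem~\ref{thm:gap} rests on the fact that every irreducible, non-spherical, non-affine Coxeter group acts on a $\CAT(-1)$ complex whose maximal simplices have one of $38$ fixed shapes.
The necessary curvature bound (cf.~Thm.~\ref{thm:cat}) also proves the $\CAT(0)$ Conjecture of Barnhill \cite{Bar}.
The proofs of the three theorems are independent of each other.

\section{Growth of finitely generated groups}\label{s:growth}

Let $X=X^{-1}$ be a finite generating set of $G$, and let $|g|$ be the word length.
Let $a_n^{(G,X)}$ and $b_n^{(G,X)}$ be the cardinalities of the sphere and of the ball of radius $n$, and let $\omega(G,X)=\limsup_n (a_n^{(G,X)})^{1/n}$.
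For infinite $G$ this equals $\lim_n (b_n^{(G,X)})^{1/n}$, and it does not increase under passing to quotients.

\subsection{Actions on $\CAT(-1)$ spaces}
Let $\Delta$ be a complete $\CAT(-1)$ space. Two of its properties will be used.
First, if $\gamma\colon[0,d]\to\Delta$ is a geodesic and $f(t)=\cosh d(\gamma(t),z)$, then
\begin{equation}\label{eq:cosh}
f(t)\sinh d\leq f(0)\sinh(d-t)+f(d)\sinh t,\quad\text{hence}\quad f(d)\geq f(0)\cosh d+f'(0)\sinh d,
\end{equation}
where $f'(0)$ is the right derivative; moreover $|f'(0)|\leq f(0)$. These inequalities pass to convergent positive linear combinations.

Second, let $(x|y)_p$ be the Gromov product, and put $[xy]=e^{-(x|y)_p}$. For every base point $p$,
\begin{equation}\label{eq:ptolemy}
[xy]\leq[xz]+[zy],\quad\text{or equivalently}\quad [xy][zw]\leq[xz][yw]+[xw][yz],
\end{equation}
and $[\,\cdot\,\cdot\,]$ extends continuously to the boundary, where it is a metric (cf.~\cite{NS}). In particular $(x|y)_p\geq\min\{(x|z)_p,(z|y)_p\}-\log2$.

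With an unspecified constant, the next result follows from \cite{BF}. The combination of a barycentre with a free semigroup goes back to \cite{BCG}.

\begin{pro}\label{pro:growth}
Let $G=\langle X\rangle$ act isometrically on $\Delta$, preserving no geodesic line. Suppose that every point is moved by at least $1/28$ by some element of $X$. Then $\log\omega(G,X)\geq 0.002$.
\end{pro}

\begin{proof}
Suppose that $\log\omega(G,X)<0.002$. The sequence $M_k(p)=\max_{|g|\leq k}d(p,gp)$ is subadditive, so $L=\lim_k M_k(p)/k$ exists, does not depend on $p$, and satisfies $M_k(p)\geq kL$. Put $a=L+0.002$.

\smallskip\noindent\textbf{Step 1: a base point.}
Fix $o\in\Delta$. As $a>L+\log\omega(G,X)$, the series
\[F(q)=\sum_{g\in G}e^{-a|g|}\cosh d(q,go)\]
converges. By \eqref{eq:cosh}, applied to midpoints, minimising sequences of $F$ are Cauchy. Hence $F$ has a minimum point $p$, and $F(q)\geq F(p)\cosh d(p,q)$ for all $q$. Since $F(gp)\leq e^{a|g|}F(p)$,
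\begin{equation}\label{eq:Mn}
M_n(p)\leq na+\log2\quad\text{for all }n.
\end{equation}
Choose $x\in X$ with $d=d(p,xp)\geq1/28$, and let $\gamma$ be the geodesic from $p$ to $xp$. The function
\[F(x^{-1}q)=\sum_{g}e^{-a|g|+c_g}\cosh d(q,go),\qquad\text{where }|c_g|\leq a,\]
is minimal at $xp$. Thus $\phi(t)=F(x^{-1}\gamma(t))$ satisfies $\phi(0)\geq\phi(d)\cosh d$, and \eqref{eq:cosh} gives $\phi'(0)/\phi(0)\leq-\tanh d$.

Let $u_g\in[-1,1]$ be the right derivative of $\log\cosh d(\gamma(t),go)$ at $0$. Let $E_\lambda$ be the mean with respect to the probability on $G$ proportional to $e^{-a|g|+\lambda c_g}\cosh d(p,go)$.
Then $E_0u\geq0$, since $p$ minimises $F$, and $E_1u=\phi'(0)/\phi(0)$. The derivative of $E_\lambda u$ in $\lambda$ is the covariance of $u$ and $c$, which has absolute value at most $a$. Therefore
\[a\geq\tanh(1/28)>0.0356.\]

\noindent\textbf{Step 2: a short hyperbolic element.}
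Let $n=165$ and $s=M_{2n}(p)-M_n(p)$. By \eqref{eq:Mn},
\[s\geq n(2L-a)-\log 2=n(a-0.004)-\log2>4.5>\tfrac52\log6.\]
Choose $f,g$ of length at most $n$ with $d(p,fgp)=M_{2n}(p)$, and let $k_0=(f^{-1}p|gp)_p$. Then $d(p,fp)$ and $d(p,gp)$ are both at least $2k_0+s$.
By \eqref{eq:ptolemy}, one of the products
\[(f^{-1}p|fp)_p,\qquad (fp|g^{-1}p)_p,\qquad (g^{-1}p|gp)_p\]
is at most $k=k_0+\log3$. Accordingly, let $p_0=p,p_1,p_2,\dots$ be the images of $p$ under the initial subwords of $fff\cdots$, of $fgfg\cdots$, or of $ggg\cdots$. Then
\[(p_{i-1}|p_{i+1})_{p_i}\leq k,\qquad d(p_i,p_{i+1})\geq2k+2\log2+\epsilon,\qquad\text{where }\epsilon=s-\log36>\tfrac12\log6.\]
By induction $(p_0|p_{i+1})_{p_i}\leq k+\log2$. Indeed, the bound for $i-1$ gives $(p_0|p_{i-1})_{p_i}>k+\log2$, and hyperbolicity then gives the bound for $i$.
Hence $d(p_0,p_{i+1})\geq d(p_0,p_i)+\epsilon$. So one of $f^2$, $fg$, $g^2$ is a hyperbolic isometry $g_1$ of translation length $T\geq\log6$, and $|g_1|\leq330$.

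\smallskip\noindent\textbf{Step 3: a free semigroup.}
Some $x\in X$ moves the axis of $g_1$; let $g_2=xg_1x^{-1}$. Let $\xi,\eta$ be the attracting and $\xi',\eta'$ the repelling fixed points of $g_1,g_2$.
After inverting $g_2$, and then both elements, if necessary,
\[[\xi\eta][\xi'\eta']\leq[\xi\eta'][\xi'\eta]\quad\text{and}\quad\xi\neq\eta.\]
By \eqref{eq:ptolemy}, $2[\xi\eta'][\xi'\eta]\geq[\xi\xi'][\eta\eta']>0$. For $z\in\Delta$ put
\[\chi_1(z)=\frac{[z\xi][\xi'\eta]}{[z\xi'][\xi\eta]},\qquad \chi_2(z)=\frac{[z\eta][\xi\eta']}{[z\eta'][\xi\eta]}.\]
Then $\chi_i(g_iz)=e^{-T}\chi_i(z)$, so the sets $U_i=\{\chi_i\leq2/5\}$ are non-empty.
Let $z\in U_2$, and let $P,Q$ be the numerator and the denominator of $\chi_1(z)$. Using \eqref{eq:ptolemy} in the first and in the third inequality,
\[|P-Q|\leq[z\eta][\xi\xi']\leq\frac25\,\frac{[\xi\eta]}{[\xi\eta']}\,[z\eta'][\xi\xi']
\leq\frac25\,\frac{[\xi\eta]}{[\xi\eta']}\bigl([z\xi][\xi'\eta']+[z\xi'][\xi\eta']\bigr)\leq\frac25(P+Q).\]
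Thus $3/7\leq\chi_1\leq7/3$ on $U_2$, and symmetrically for $\chi_2$ on $U_1$.
It follows that $U_1\cap U_2=\emptyset$ and $g_i(U_1\cup U_2)\subseteq U_i$. Hence $g_1,g_2$ generate a free semigroup, and $\log\omega(G,X)\geq(\log2)/332>0.002$, a contradiction.
\end{proof}

\section{Coxeter groups}\label{s:cox}

For the facts in this section we refer to \cite{BB,Dav,Kra}. Throughout, $\WS$ is a Coxeter system of finite rank with Coxeter matrix $(m_{s,t})$ and length function $\ell$.
The group $W$ is virtually abelian if all its irreducible components are spherical or affine, and it has exponential growth otherwise.

\subsection{Roots and walls}
Let $V$ be the real vector space with basis $(\alpha_s)_{s\in S}$ and form $B(\alpha_s,\alpha_t)=-\cos(\pi/m_{s,t})$, and let $\Phi\subseteq V$ be the root system.
The height $\hgt$ is the sum of the coordinates; only finitely many positive roots have height below a given bound.

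A root $\beta$ determines a reflection $r_\beta$ and a wall $H_\beta$, which cuts the Cayley graph into two convex sides. Two roots, or their walls, \emph{cross} if $|B(\alpha,\beta)|<1$. This happens if, and only if, $H_\beta$ has edges on both sides of $H_\alpha$.
If two distinct walls do not cross and $1$ lies between them, then their positive roots satisfy $B(\alpha,\beta)\leq-1$.

Let $N(w)$ be the set of positive roots (or walls) separating $1$ from $w$. A product is \emph{reduced} if the lengths of its factors add up. If $w=uv$ is reduced, then $u$ is a \emph{prefix} of $w$, written $u\leq w$, and $v$ is a \emph{suffix}. One has $u\leq w$ if, and only if, $N(u)\subseteq N(w)$.

The \emph{Demazure product} is the associative product on $W$ for which $w*s$ is the longer of $w$ and $ws$. For all $u,v$ there are reduced factorisations
\begin{equation}\label{eq:demazure}
u*v=u'v=uv',\qquad \ell(u')\leq\ell(u),\quad \ell(v')\leq\ell(v).
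\end{equation}

\subsection{Small roots}\label{ss:small}
By \cite{BrH} there is a finite set $\Sigma$ of positive roots, containing the simple ones, with the following properties. Every positive root outside $\Sigma$ fails to cross some other positive root. The sets $\Sigma(w)=\Sigma\cap N(w)$ satisfy
\[\Sigma(sw)=\{\alpha_s\}\cup(\Sigma\cap s\Sigma(w))\quad\text{whenever }\alpha_s\notin\Sigma(w),\text{ i.e., }\ell(sw)>\ell(w).\]

\subsection{Parabolic subgroups}\label{ss:par}
Intersections of parabolic subgroups are parabolic (cf.~\cite{Qi}).
If $\WS$ is irreducible, then the normaliser of an infinite proper parabolic subgroup lies in a proper parabolic subgroup.
Indeed, if $K\subseteq S$ has no spherical component, the normaliser of $W_K$ is $W_K\times W_{K^\perp}$, where $K^\perp$ consists of the elements of $S\setminus K$ commuting with $K$ (cf.~\cite{Deo}, \cite[\S3.1]{Kra}).

\subsection{Minimal systems}\label{ss:min}
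Write $(W_0,J)\preceq\WS$ if $J$ can be embedded in $S$ so that $m^0_{s,t}\leq m_{s,t}$ for all $s,t\in J$.
Every irreducible, non-spherical, non-affine system lies above a $\preceq$-minimal one.
McMullen showed that there are $38$ minimal systems. Their ranks lie between $3$ and $10$, and for each of them the spectral radius $\rho$ of the matrix $1-B$ satisfies $4\rho^2\geq2+\lambda_L+\lambda_L^{-1}$, where $\lambda_L=1.17628\dots$ is Lehmer's number (cf.~\cite[\S\S5--6]{McM}). In particular, $\rho>1.0032$.

\section{Curvature of subcomplexes of the Coxeter complex}\label{s:cat}

Let $J\subseteq S$ with $|J|\geq2$. Let $\Delta(W,J)$ be the full subcomplex of the Coxeter complex on the vertices $wW_{S\setminus\{s\}}$ of types $s\in J$. Its maximal simplices correspond to the cosets of $W_{S\setminus J}$.

Let $\sigma$ be a compact simplex of constant curvature $\kappa\in\{1,0,-1\}$, with facets $\sigma_s$ for $s\in J$, whose dihedral angles satisfy
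\begin{equation}\label{eq:angles}
\pi/m_{s,t}\leq\theta_{s,t}\leq\pi/2.
\end{equation}
If $|J|=2$ we require $\kappa=1$, and $\theta_{s,t}$ is the length of $\sigma$.
Identify every maximal simplex with $\sigma$, the vertex of type $s$ being opposite to $\sigma_s$. This makes $\Delta=\Delta(W,J)=\bigcup_w w\sigma$ a complete geodesic space on which $W$ acts isometrically (cf.~\cite[Ch.~I.7]{BH}).
The folding map $\Delta\to\sigma$ is $W$-invariant and $1$-Lipschitz.
The complement of the fixed set of a reflection consists of two disjoint open \emph{sides}, which the reflection interchanges, and no closed simplex meets both.

\begin{thmx}\label{thm:cat}
If \eqref{eq:angles} holds, then $\Delta(W,J)$ is $\CAT(\kappa)$.
\end{thmx}

For $\kappa\leq0$ and $\theta_{s,t}=\pi/m_{s,t}$ these complexes were introduced by Barnhill. She conjectured that they are $\CAT(0)$, proved this in dimension two, and deduced from the conjecture a characterisation of the Coxeter groups with property $\mathrm{FA}_n$ (cf.~\cite{Bar}). The following lemma is due to her; a short proof is included.

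\begin{lem}\label{lem:girth}
If $J=\{s,t\}$, every cycle in the graph $\Delta(W,J)$ has at least $2m_{s,t}$ edges.
\end{lem}

\begin{proof}
Let $m=m_{s,t}$. Define $\pr\colon W\to W_J$ by deleting from a reduced word the letters outside $J$ and taking the Demazure product of the rest. The result is unchanged by braid moves, and it is constant on each edge $wW_{S\setminus J}$.

Consider a vertex $gW_{S\setminus\{t\}}$, with $g$ shortest in its coset, and call $gW_{S\setminus J}$ its \emph{first edge}. Then $\pr(g)$ is $1$ or ends in $t$, and every other edge $e$ at this vertex has $\pr(e)=\pr(g)*s$. The same holds with $s,t$ interchanged.

Let $e_0=W_{S\setminus J},e_1,e_2,\dots$ be a path without backtracking. We claim that $\ell(\pr(e_i))=i$ for $i\leq m$.
The edge $e_0$ is first at both ends. Suppose that $\ell(\pr(e_{i-1}))=i-1<m$, and that $e_{i-1}$ is first at the vertex shared with $e_i$, say of type $t$. Then $\pr(e_i)=\pr(e_{i-1})s$ has length $i$. If $i<m$ this element does not end in $t$, so $e_i$ is first at its other vertex. The claim follows.

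A cycle with $n<2m$ edges may be assumed to contain $e_0$. Reading it in both directions gives $i=\ell(\pr(e_i))=n-i$ for $i=\lfloor n/2\rfloor+1$, which is absurd.
\end{proof}

We use the following criteria for a connected complex of piecewise constant curvature $\kappa$ with finitely many shapes, all of whose vertex links are $\CAT(1)$ (cf.~\cite[Thm.~II.5.4]{BH}; for the second, its proof and that of \cite[Prop.~II.4.16]{BH}).
If $\kappa\leq0$ and the complex is simply connected, it is $\CAT(\kappa)$.
If $\kappa=1$ and the complex is not $\CAT(1)$, its injectivity radius $r$ lies in $(0,\pi)$ and has these properties:
\begin{itemize}
\item points at distance less than $r$ are joined by a unique geodesic;
\item there exist two distinct geodesics of length $r$ with the same endpoints, and any two such geodesics form an isometrically embedded circle.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:cat}]
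We use induction on $|J|$, the case $|J|=2$ being Lemma~\ref{lem:girth}. Let $|J|\geq3$.
The link of a vertex of type $s$ is $\Delta(W_{S\setminus\{s\}},J\setminus\{s\})$, metrised by a spherical simplex with the same dihedral angles. So it is $\CAT(1)$.
Moreover $\Delta$ is simply connected, because each defining relation of $W$ lies in some $W_{S\setminus\{s\}}$ with $s\in J$ (cf.~\cite[Thm.~9.1.3]{Dav}). This settles the case $\kappa\leq0$.

Let $\kappa=1$, and write $\sigma=\{p\in\mathbb S^{|J|-1}\mid\langle p,e_s\rangle\geq0\text{ for all }s\in J\}$, with unit vectors $e_s$ such that $\langle e_s,e_t\rangle=-\cos\theta_{s,t}\leq0$.
Suppose that $\Delta$ is not $\CAT(1)$. Let $r$ be as above, and let $\gamma$ be an isometrically embedded circle of length $2r$.
It decomposes into finitely many maximal open arcs contained in open simplices, called \emph{segments}, and their endpoints, called \emph{corners}. There are corners, since a simplex contains no closed geodesic.

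\smallskip\noindent\textbf{Step 1: segments meet facets orthogonally.}
Let $x$ be a corner, and let $F^+,F^-$ be the open simplices containing the two adjacent segments. They do not lie in a common closed simplex, for otherwise $\gamma$ would be straight at $x$ in that simplex, and $x\in F^+=F^-$.
Choose $w,w'$ with $F^+\subseteq w\sigma$, $F^-\subseteq w'\sigma$ and $\ell(w^{-1}w')$ minimal. We may assume that $w=1$; let $s\in S$ satisfy $\ell(sw')<\ell(w')$.
By minimality $s$ fixes neither $F^+$ nor $F^-$. So these lie on opposite sides of $s$, and $s\in J$ and $x\in\sigma_s$.

The connected set $\gamma\setminus\{x\}$ meets both sides, hence contains a point $y$ fixed by $s$. If $d(x,y)<r$, the shorter arc of $\gamma$ from $x$ to $y$ would be the unique geodesic, hence fixed by $s$, which is false.
So $d(x,y)=r$. Let $\gamma^+$ be the half of $\gamma$ from $x$ to $y$ starting in $F^+$. Then $\gamma^+\cup s\gamma^+$ is an isometrically embedded circle, and $d(p,sp)=2d(p,x)$ for $p\in\gamma^+$ near $x$.

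The projection $p'$ of $p$ to the great sphere $e_s^\perp$ is proportional to $p-\langle p,e_s\rangle e_s$. It lies in $\sigma_s$, because $\langle e_s,e_t\rangle\leq0$ for $t\neq s$. Hence $d(p,sp)\leq2d(p,p')$, which forces $p'=x$. Thus the segment leaves $x$ in the direction $e_s$.

\smallskip\noindent\textbf{Step 2: segments are edges.}
Fold a segment into $\sigma$. By Step~1 it leaves a facet $\sigma_s$ in the direction $e_s$, and reaches a facet $\sigma_t$ in the direction $-e_t$. Its length is less than $\pi$, so $s\neq t$, and it lies in the plane spanned by $e_s$ and $e_t$.
Its points $p$ have $\langle p,e_s\rangle>0$ and $\langle p,e_t\rangle>0$, so $p=ae_s+be_t$ with $a,b>0$. For $q\in J\setminus\{s,t\}$,
\[0\leq\langle p,e_q\rangle=a\langle e_s,e_q\rangle+b\langle e_t,e_q\rangle\leq0.\]
Therefore the segment is the edge with vertices of types $s,t$, its length is $\theta_{s,t}$, and
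\begin{equation}\label{eq:orth}
\theta_{s,q}=\theta_{t,q}=\pi/2\quad\text{for all }q\in J\setminus\{s,t\}.
\end{equation}

\noindent\textbf{Step 3: conclusion.}
Suppose that some edge of $\gamma$ has $\theta_{s,t}<\pi/2$. By \eqref{eq:orth}, applied to the adjacent edges, all edges of $\gamma$ have types $s,t$. Then $\gamma$ is a cycle in $\Delta(W,\{s,t\})$, and its length is at least $2m_{s,t}\theta_{s,t}\geq2\pi$ by Lemma~\ref{lem:girth}, a contradiction.
Otherwise all edges have length $\pi/2$, so $\gamma$ has exactly three edges. But by Step~1 the two neighbours of a corner lie on opposite sides of a reflection, so they are not joined by an edge.
\end{proof}

\section{The minimal growth rate of subgroups}\label{s:gap}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Among the homomorphisms from $G$ to Coxeter groups whose image is not virtually abelian, choose one with target $\WS$ of least rank, and replace $G$ by its image.
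Then $G$ lies in no proper parabolic subgroup, and $\WS$ is irreducible, non-spherical and non-affine.

Let $(W_0,J)\preceq\WS$ be minimal, with $J\subseteq S$, and let $B_0$ and $\rho$ be as in \S\ref{ss:min}. Choose $0<\lambda<1$ with $\lambda\rho>1.0032$, and put
\[Q=(1-\lambda)1+\lambda B_0 .\]
By minimality the proper principal submatrices of $B_0$ are positive semidefinite, so those of $Q$ are positive definite.
By interlacing, $Q$ has one negative eigenvalue $-\eta=1-\lambda\rho<-0.0032$, and the others are positive.

Let $(e_s)_{s\in J}$ be a basis of Minkowski space with Gram matrix $Q$. The extremal rays of the cone $\{p\mid\langle p,e_s\rangle\geq0\text{ for all }s\}$ are timelike. They lie in one half of the timelike cone, because they all pair positively with the timelike Perron--Frobenius vector.
So this cone defines a compact hyperbolic simplex $\sigma$, and $\cos\theta_{s,t}=\lambda\cos(\pi/m^0_{s,t})$ shows that \eqref{eq:angles} holds. By Theorem~\ref{thm:cat}, $\Delta=\Delta(W,J)$ is $\CAT(-1)$.
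It remains to check the hypotheses of Proposition~\ref{pro:growth}.

Let $p\in\Delta$. After conjugating $G$ we may assume that $p\in\sigma$. The numbers $y_s=\langle p,e_s\rangle\geq0$ satisfy
\[-1=y^{T}Q^{-1}y\geq-|y|^2/\eta .\]
Since $|J|\leq10$, there is $s\in J$ with $\sinh d(p,\sigma_s)\geq y_s>\sqrt{0.00032}>\sinh(1/56)$.
Some $x\in X$ lies outside $W_{S\setminus\{s\}}$, so $p$ and $xp$ lie in the open stars of two distinct vertices of type $s$.
Every path from $p$ to $xp$ therefore folds to a loop in $\sigma$, based at $p$, which meets $\sigma_s$. Hence $d(p,xp)>1/28$.

Suppose that $G$ preserves a line. Point stabilisers in $W$ are proper parabolic subgroups, so the pointwise stabiliser $P$ of the line is one too. As $G$ normalises $P$, the group $P$ is finite by \S\ref{ss:par}.
Now $G/(G\cap P)$ embeds in $\operatorname{Isom}(\mathbb R)$, and $G$ is residually finite. So $G$ is virtually abelian, which is excluded.

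Thus $\omega(G,X)\geq e^{0.002}>1.002$.
\end{proof}

\section{Generating sets of reflections}\label{s:refl}

The proof of Theorem~\ref{thm:refl} is a dimension count, based on the divided differences of the nil-Hecke ring of Kostant and Kumar \cite{KK}.
Let $K$ be the field of fractions of the symmetric algebra of $V$. For $f\colon W\to K$, $\beta\in\Phi$, $v\in V$ and $u\in W$ put
\[(D_\beta f)(w)=\frac{f(w)-f(wr_\beta)}{w\beta},\qquad (m_vf)(w)=(wv)f(w),\qquad (T_uf)(w)=f(wu).\]
The operators $D_s=D_{\alpha_s}$ have square zero and satisfy the braid relations (cf.~\cite[\S4]{KK}, and \cite[Ch.~IV]{Hil} for arbitrary dihedral groups).
So $D_w$ is defined by any reduced word for $w$, and non-reduced words give $0$. Let
\[F_n=\{f\colon W\to K\mid D_wf=0\text{ whenever }\ell(w)>n\},\qquad F_{-1}=0.\]
For $n\geq0$ one has $f\in F_n$ if, and only if, $D_sf\in F_{n-1}$ for all $s\in S$.

\begin{lem}\label{lem:Fn}
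One has $\dim_KF_n=b_n^{\WS}$, and $D_\beta F_n\subseteq F_{n-1}$ for all $\beta\in\Phi$.
\end{lem}

\begin{proof}
The value $(D_wf)(1)$ is a non-zero multiple of $f(w)$ plus a combination of values of $f$ at shorter elements. Hence $f\mapsto((D_wf)(1))_{w\in W}$ is a linear automorphism of $K^W$.
Since $D_uD_w$ is $0$, or is $D_{uw}$ with $uw$ reduced, it maps $F_n$ onto the families supported on $\{w\mid\ell(w)\leq n\}$. This gives the dimension.

The identity $D_sm_v=m_{sv}D_s+2B(v,\alpha_s)$ shows, by induction on $n$, that $m_vF_{n-1}\subseteq F_n$. Therefore $T_s=1-m_{\alpha_s}D_s$ preserves $F_n$, and so does every $T_u$. Finally, $D_{u\alpha_s}=T_uD_sT_u^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:refl}]
(i) We show by induction on $n\geq-1$ that a function $f\in F_n$ vanishing on the $R$-ball of radius $n$ is zero. Let $n\geq0$.
For $r_\beta\in R$ the function $D_\beta f$ lies in $F_{n-1}$ and vanishes on the $R$-ball of radius $n-1$, so it is zero. Thus $f(wr)=f(w)$ for all $w\in W$ and $r\in R$. As $R$ generates $W$, the function $f$ is constant, and $f(1)=0$.
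Hence $b_n^{(W,R)}\geq\dim_KF_n=b_n^{\WS}$.

(ii) The group $W'=\langle R\rangle$ has a finite Coxeter generating set $S'$ whose $W'$-conjugates are exactly the reflections of $W$ lying in $W'$ (cf.~\cite{Dye}). By (i) and \cite[Thm.~B]{Ter}, $\omega(W',R)\geq\omega(W',S')\geq\tau$.
\end{proof}

The bound is attained by $E_{10}$. Applying (i) twice gives the following statement, obtained in \cite{Ter} for generating sets related by diagram twists.

\begin{cor}
Two Coxeter generating sets of $W$ with the same set of reflections have the same Poincar\'e series.
\end{cor}

\section{Growth rates and Perron numbers}\label{s:perron}

A real algebraic integer is a \emph{Perron number} if it exceeds the absolute value of each of its other conjugates.
The growth rate of a Coxeter system is the largest of those of its components. So in this section $\WS$ is irreducible, non-spherical and non-affine. We write $\omega=\omega\WS>1$ and $p(t)=\sum_wt^{\ell(w)}$.

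As in \cite{KT1,KT2}, the aim is to apply the Perron--Frobenius theorem to an automaton. Instead of normal forms we use all reduced words, with weights as in \cite{Can}.

\subsection{Separated walls}
The next lemma is a form of the rank-one property of $W$ (cf.~\cite{CF,CS}). We give a direct proof.

\begin{lem}\label{lem:sep}
There are roots $\alpha,\alpha'$ with $|B(\alpha,\alpha')|>1$ such that no root crosses both.
\end{lem}

\begin{proof}
Let $C(\alpha,\alpha')$ be the set of roots crossing both $\alpha$ and $\alpha'$.

\smallskip\noindent\textbf{Step 1: a pair whose sum has full support.}
Call a pair of positive roots \emph{good} if $c=-B(\alpha,\alpha')\geq1$, and $v=\alpha+\alpha'$ satisfies $B(v,\alpha_s)\leq0$ for all $s\in S$.
As $\Phi$ is infinite, pairs of positive roots with $c\geq1$ exist by \S\ref{ss:small}. One which minimises $\hgt(v)$ is good: if $B(v,\alpha_s)>0$, then $\alpha_s\neq\alpha,\alpha'$, and applying $s$ lowers the height.

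Take a good pair for which the support $J$ of $v$ is maximal. Passing to the good pair $(r_{\alpha'}\alpha,r_\alpha\alpha')$, whose sum is $(1+2c)v$, we may assume that both roots have support $J$.
Suppose that $t\notin J$ is adjacent to $J$ in the Coxeter graph, and say $B(\alpha,\alpha_t)\leq B(\alpha',\alpha_t)<0$. Then $(\alpha,t\alpha')$ is good, because $B(\alpha+t\alpha',\alpha_t)=B(\alpha-\alpha',\alpha_t)\leq0$, and it has larger support. Hence $J=S$.

\smallskip\noindent\textbf{Step 2: finiteness.}
Let $I=\{s\mid B(v,\alpha_s)=0\}$. As $\WS$ is not affine, $I\neq S$. So $2-2c=B(v,v)<0$, i.e., $c>1$.
The part $v_0$ of $v$ supported on a component $I_0$ of $I$ satisfies $B(v_0,\alpha_s)\geq0$ for all $s\in I_0$, at least once strictly. By Perron--Frobenius, $B$ is positive definite on the span of $I_0$. So $W_I$ is finite.

The linear form $y(\beta)=\sum_{u\in W_I}\hgt(u\beta)$ vanishes on $\alpha_s$ for $s\in I$. Hence on positive roots it is bounded by a constant multiple of $-B(v,\beta)$. For positive roots outside the finite root system of $W_I$ one has $y(\beta)\geq\hgt(\beta)$.
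Therefore $|B(v,\beta)|\to\infty$ on $\Phi$, and $C(\alpha,\alpha')$ is finite.

It also follows that the vectors whose pairing with $\Phi$ is bounded form a proper invariant subspace. By irreducibility it contains no root. So for every root $\beta$ there is a root $\delta$ with $|B(\beta,\delta)|>1$.

\smallskip\noindent\textbf{Step 3: removing the crossing roots.}
Among all pairs with $|B(\alpha,\alpha')|>1$ choose one with $|C(\alpha,\alpha')|$ minimal, and suppose that $\beta\in C(\alpha,\alpha')$.
If $H_{\alpha'}$ separates $H_\alpha$ from $H_{\alpha''}$, then $C(\alpha,\alpha'')\subseteq C(\alpha,\alpha')$. So it suffices to find such an $\alpha''$ which does not cross $\beta$ and has $|B(\alpha,\alpha'')|>1$.

Let $\Pi$ be the plane spanned by $\alpha,\alpha'$, and let $g=r_\alpha r_{\alpha'}$. It fixes $\Pi^\perp$ pointwise, and acts on $\Pi$ with isotropic eigenvectors and positive eigenvalues different from $1$.
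Thus, if $\delta\notin\Pi^\perp$, then in one of the two limits $n\to\pm\infty$ one has $|B(g^n\delta,\gamma)|\to\infty$ for all roots $\gamma\in\Pi$.

If $\beta\notin\Pi^\perp$, take $\alpha''=g^{-n}\alpha$ with $|n|$ large and $|B(g^n\beta,\alpha)|>1$, interchanging the names of $\alpha$ and $\alpha'$ if necessary.

If $\beta\in\Pi^\perp$, choose a root $\delta$ with $|B(\beta,\delta)|>1$. Then $\delta\notin\Pi^\perp$, since otherwise the infinitely many roots of $\langle r_\beta,r_\delta\rangle$ would lie in $C(\alpha,\alpha')$.
Choose $n$ such that $|B(g^n\delta,\gamma)|>1$ for $\gamma=\alpha,\alpha',r_{\alpha'}\alpha$. Neither $g^n\delta$ nor $r_{\alpha'}g^n\delta$ crosses $\beta$, and one of them lies on the required side of $H_{\alpha'}$.
\end{proof}

Fix $z_0\in W$ such that $q_0=\Sigma(z_0)$ is maximal under inclusion. Then
\begin{equation}\label{eq:reset}
z_0\leq w\quad\Longrightarrow\quad\Sigma(w)=q_0 .
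\end{equation}

\begin{lem}\label{lem:slab}
There are an element $z\in W$ having $z_0$ as a prefix and as a suffix, and an infinite convex set $\ca S\subseteq W$, such that for every reduced product $w=uzv$ the following hold.
\begin{enumerate}
\item[(i)] Every geodesic from $1$ to $w$ meets $u\ca S$.
\item[(ii)] If $x\in u\ca S$ and $x\leq w$, then $uz_0\leq x\leq uzz_0^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\alpha,\alpha'$ be as in Lemma~\ref{lem:sep}. The walls of the infinite dihedral group $D=\langle r_\alpha,r_{\alpha'}\rangle$ form a nested chain, and no wall crosses two consecutive ones.
The region between two consecutive walls is a convex fundamental domain for $D$. It is infinite, because $W$ has exponential growth.

Choose $e$ such that $N(e)$ contains $2\ell(z_0)+4$ consecutive walls of a translate of the chain, and let $z=z_0*e*z_0$. By \eqref{eq:demazure}, $z$ has $z_0$ as a prefix and as a suffix, and $z=z'ez''$ is reduced for some $z',z''$.
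So $N(z)$ contains $2\ell(z_0)+4$ consecutive walls of a translate of the chain. The middle four, say $H_1,\dots,H_4$ in this order, separate $1$ and $z_0$ from $zz_0^{-1}$ and $z$.
Let $\ca S$ be the region between $H_2$ and $H_3$. Then (i) is clear.

For (ii), suppose that $H\in N(uz_0)\setminus N(x)$. A geodesic from $1$ to $uz_0$ passes through $H$ before $uH_1$, and a geodesic from $x$ to $w$ passes through $H$ beyond $uH_2$. So $H$ crosses both $uH_1$ and $uH_2$, which is impossible.
In the same way, a wall in $N(x)\setminus N(uzz_0^{-1})$ would cross $uH_3$ and $uH_4$.
\end{proof}

\subsection{The weighted automaton}
Consider the finite directed graph with vertices $\Sigma(w)$, for $w\in W$, and with an edge $\Sigma(w)\to\Sigma(sw)$ labelled $s$ whenever $\ell(sw)>\ell(w)$ (cf.~\S\ref{ss:small}).
The paths starting at $\Sigma(w)$ correspond to the reduced words, read from right to left, of the elements $x$ for which $xw$ is reduced.

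Give each edge ending at $q$ the weight $1/d(q)$, where $d(q)$ is the number of simple roots in $q$, and let $A$ be the weighted adjacency matrix. The weight of a path is the product of the weights of its edges.
Since $d(\Sigma(w))$ is the number of left descents of $w$, the paths from $\emptyset$ spelling $w$ have total weight $1$, by induction on $\ell(w)$.
Hence $a_n^{\WS}$ is the sum of the row $\emptyset$ of $A^n$. Every vertex is reachable from $\emptyset$, so $A$ has spectral radius $\omega$.

By \eqref{eq:demazure} and \eqref{eq:reset}, applied to $z_0*w$, the vertex $q_0$ is reachable from every vertex. So the set $\ca T$ of vertices reachable from $q_0$ is a strongly connected component which no path leaves. It contains $\Sigma(y)$ whenever $z_0$ is a suffix of $y$.

\begin{proof}[Proof of Theorem~\ref{thm:perron}]
Let $z,\ca S$ be as in Lemma~\ref{lem:slab}, and let $b=b_{\ell(z)}^{\WS}$. Let $\ca U$ and $\ca V$ be the sets of those $u$ and $v$ for which $uz$, respectively $zv$, is reduced.
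For $g\in W$ write $g*z=uz=gz'$ as in \eqref{eq:demazure}. The map $g\mapsto u\in\ca U$ does not increase length, and is at most $b$-to-one. Arguing symmetrically for $\ca V$, one obtains
\begin{equation}\label{eq:dense}
\sum_{u\in\ca U}t^{\ell(u)}\geq p(t)/b,\qquad\sum_{v\in\ca V}t^{\ell(v)}\geq p(t)/b\qquad\text{for }0<t<1/\omega.
\end{equation}

\noindent\textbf{Step 1: the pole of $p$ at $1/\omega$ is simple.}
For $u\in\ca U$ and $v\in\ca V$ one has $\Sigma(zv)=q_0=\Sigma(z)$, so $w=uzv$ is reduced.
Fix a geodesic from $1$ to $w$. By Lemma~\ref{lem:slab}, $u$ is within distance $\ell(z)$ of one of its vertices. Hence $w$ arises from at most $b(\ell(w)+1)$ pairs $(u,v)$, and \eqref{eq:dense} gives
\[t^{\ell(z)}p(t)^2\leq b^3\,(tp(t))'.\]
The order $k\geq1$ of the pole thus satisfies $2k\leq k+1$.

\smallskip\noindent\textbf{Step 2: $\ca T$ is the only component of spectral radius $\omega$.}
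Let $u\in\ca U$. By Lemma~\ref{lem:slab}, every reduced word for $uz$ has a final subword of length at most $\ell(z)$ whose value has $z_0$ as a suffix. So every path from $\emptyset$ spelling $uz$ lies in $\ca T$ from time $\ell(z)$ on.
These paths have total weight $1$. Hence the number of $u\in\ca U$ of length $n$ is $O(\|A_{\ca T}^n\|)$, where $A_{\ca T}$ is the block of $A$ given by $\ca T$. By \eqref{eq:dense}, $A_{\ca T}$ has spectral radius $\omega$.

Suppose that another component $\ca C$ has spectral radius $\omega$. Consider the paths which follow a fixed route from $\emptyset$ to a vertex of $\ca C$, make a closed path there, follow a fixed route to $q_0$, and make a closed path there.
Their weighted generating series has a pole of order at least two at $1/\omega$, and it is dominated by $p(t)$. This contradicts Step~1.

\smallskip\noindent\textbf{Step 3: $\ca T$ is aperiodic.}
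The set $\ca S$ is connected and infinite, and it contains a prefix of $z$. So there are $x\in\ca S$ and $s\in S$ such that $xs\in\ca S$, and $x$ is a prefix of $z$ while $xs$ is not. Put $y=x^{-1}z$.
By Lemma~\ref{lem:slab}, $z_0$ is a prefix of $x$ and a suffix of $y$. In particular $\Sigma(y)\in\ca T$.

Since $xs\not\leq z$, one has $\ell(xs)>\ell(x)$ and $\ell(sy)>\ell(y)$. Thus the wall of the reflection $r=xsx^{-1}$ is not in $N(z)=N(x)\cup xN(y)$. Hence $\ell(xsy)=\ell(rz)>\ell(z)$, so the product $xsy$ is reduced.
By \eqref{eq:reset}, $\Sigma(xy)=\Sigma(xsy)=q_0$. This gives two paths in $\ca T$ from $\Sigma(y)$ to $q_0$, of lengths $\ell(x)$ and $\ell(x)+1$.

\smallskip
By Steps 2 and 3 and the Perron--Frobenius theorem, $\omega$ is a simple eigenvalue of $A$, and all other eigenvalues have smaller absolute value. So $1/\omega$ is the only pole of $p$ in the disc $|t|\leq1/\omega$, which gives the asymptotic formula.

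Finally, $p$ is a rational function whose series has integer coefficients. By Fatou's lemma, $p=P/Q$ with coprime $P,Q\in\mathbb Z[t]$ and $Q(0)=1$. Hence $\omega$ is an algebraic integer, and the inverse of each of its conjugates is a pole of $p$. So $\omega$ is a Perron number.
\end{proof}

\section{A conjecture}\label{s:conj}

Theorem~\ref{thm:refl}(i) does not extend to arbitrary generating sets, even at the level of growth rates (cf.~\cite{BoB}). We know of no counterexample to the corresponding extension of Theorem~\ref{thm:refl}(ii).

\begin{conjx}
If a finite subset $X$ of a Coxeter group generates a subgroup $G$ which is not virtually abelian, then $\omega(G,X)\geq\tau$.
\end{conjx}

This is proven above when $X$ consists of reflections, and for arbitrary $X$ with $1.002$ in place of $\tau$. In general it remains open, even for $G=W(E_{10})$.

\end{document}
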